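\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pten}{\widehat{\otimes}_\pi}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}

\title[Amenability, type and approximation]{Amenable Banach algebras, Rademacher type and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every amenable Banach algebra of type $2$ is finite-dimensional. In particular, no infinite-dimensional $\mathcal L_p$-space with $2\le p<\infty$ carries an amenable product. The exponent is sharp, even under the approximation property: for every $1<p<2$ we construct an infinite-dimensional amenable Banach algebra which is uniformly convex, has type $p$ and has the metric approximation property. This algebra also answers a question of Runde about quotients by left ideals.
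\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex Banach algebra and let $\pi\colon A\pten A\to A$ be its multiplication map. The algebra acts on $A\pten A$ by $x\cdot(a\otimes b)\cdot y=xa\otimes by$. Let $X$ be a Banach space. This paper relates the following three properties.
\begin{enumerate}
\item $A$ is \emph{amenable} if it has a bounded \emph{approximate diagonal}, that is, a bounded net $(m_\alpha)$ in $A\pten A$ with $x\cdot m_\alpha-m_\alpha\cdot x\to0$ and $\pi(m_\alpha)x\to x$ for every $x\in A$ (see \cite{joh72}).
\item $X$ has \emph{type $p$} with constant $T$ if $\E\Vert\sum_i\varepsilon_ix_i\Vert^p\le T^p\sum_i\Vert x_i\Vert^p$ for every finite family in $X$, where the $\varepsilon_i$ are independent random signs.
\item $X$ has the \emph{approximation property} (AP) if its identity is a limit of finite-rank operators, uniformly on compact sets. It has the \emph{metric approximation property} (MAP) if these operators can be taken to be contractions.
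\end{enumerate}

The study of which Banach spaces can underlie an amenable algebra goes back to Gal\'e, Ransford and White \cite{grw}. They asked whether a reflexive amenable algebra must be finite-dimensional, and proved this when all primitive ideals have finite codimension. Johnson \cite{joh92} reached the same conclusion when the maximal left ideals are complemented (see also \cite{zha}). For Hilbert spaces the conclusion is in \cite{glw}.

Later work brought in the AP. Runde \cite{run98} showed that a reflexive amenable algebra $A$ with the AP is finite-dimensional if every operator from $A$ to $A^*$ is compact. This covers $\ell_p$ for $p>2$, but not $L_p[0,1]$. See \cite{okt} for recent work under the AP. In \cite{run01}, Runde studied amenable algebras which are $\mathcal L_p$-spaces, under the extra hypothesis that the quotients by maximal left ideals have the AP. To our knowledge, the following questions have remained open.
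\begin{enumerate}
\item[(a)] Can the extra hypothesis be dropped? For instance, can $L_p[0,1]$ with $2<p<\infty$ carry an amenable product?
\item[(b)] Is every reflexive amenable algebra with the AP finite-dimensional?
\item[(c)] If an amenable algebra has the AP, does its quotient by each closed left ideal have the AP? This is the question that closes \cite{run01}.
\end{enumerate}

We show that the dividing line is type $2$. By Theorem \ref{teotype}, every amenable algebra of type $2$ is finite-dimensional, with no assumption of reflexivity, approximation or complementation. This settles (a) for all $p\ge2$. For each $1<p<2$, Theorem \ref{teoexample} provides an infinite-dimensional, uniformly convex, amenable algebra of type $p$ with the MAP. So the answer to (b), and hence to the question of \cite{grw}, is negative. Corollary \ref{cororunde} gives a negative answer to (c). We do not decide (a) for $1<p<2$.

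Both theorems grow out of the averaging argument by which Rueda Zoca proved that almost squareness passes to projective tensor products \cite[Lemma 2.2]{rz}. A tensor $\sum a_i\otimes b_i$ is the average of the tensors $(\sum\varepsilon_ia_i)\otimes(\sum\varepsilon_ib_i)$, so it is small when the signed sums are small. In type $2$ the Gaussian form of this estimate can be reversed, as is classical. We use the reverse estimate to cut an approximate diagonal by orthogonal projections. Below type $2$ we go the other way, and build a norm in which prescribed signed sums are short enough to produce an approximate diagonal.

Several other ideas are borrowed. Paulsen and Smith \cite{ps} used Hilbert space methods on exact diagonals of operator algebras. Averaging over mutually transversal partitions comes from Szankowski's spaces without the AP \cite{sza}, which follow those of Enflo and Davie \cite{dav}. Our polynomial weight and damping multipliers are modelled on Haagerup's work on free groups \cite{haa}. Interpolation of Banach algebras was applied to the problem of \cite{grw} in \cite{bkr}.

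\textbf{Notation:} Scalars are complex. Algebra norms are submultiplicative, but an identity need not have norm one. Tensors carry the projective norm, and scalar matrices carry the Euclidean operator norm. For a row $a=(a_1,\dots,a_n)$ with entries in $X$ and a column $b=(b_1,\dots,b_n)^{t}$ with entries in $Y$, put
\[
a\odot b:=\sum_{i=1}^n a_i\otimes b_i,\qquad
\gamma(a):=\Big(\E\Big\Vert\sum_{i=1}^n g_ia_i\Big\Vert^2\Big)^{1/2},
\]
where the $g_i$ are independent standard complex Gaussian variables. We define $\gamma(b)$ in the same way. For a scalar matrix $S$ we have $aS\odot b=a\odot Sb$. The ideal property of Gaussian averages \cite[\S12]{tj} states that
\begin{equation}\label{ideal}
\gamma(aS)\le\Vert S\Vert\gamma(a),\qquad \gamma(Sb)\le\Vert S\Vert\gamma(b).
\end{equation}
Since $a\odot b=\E\,(\sum g_ia_i)\otimes(\sum\overline{g_i}b_i)$, we also have
\begin{equation}\label{average}
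\Vert a\odot b\Vert\le\gamma(a)\gamma(b).
\end{equation}
If $X$ has type $2$ with constant $T$, then so do its quotients and the spaces $\ell_2^k(X)$. Moreover $\gamma(a)^2\le T^2\sum\Vert a_i\Vert^2$, by the symmetry of the $g_i$.

\section{Main results}

We first deal with the obstruction.

\begin{theorem}\label{teotype}
Every amenable Banach algebra of type $2$ is finite-dimensional.
\end{theorem}

Two lemmas prepare the proof. The first says that, in type $2$, a tensor can be small only because its left factor is small in some directions and its right factor is small in the orthogonal ones.

\begin{lemma}\label{lemacut}
Let $X$ and $Y$ have type $2$ with constant $T$, and let $z\in X\otimes Y$ satisfy $\Vert z\Vert<\delta$.
\begin{enumerate}
\item There is a representation $z=a'\odot b'$ with $\gamma(a'),\gamma(b')\le T\sqrt\delta$.
\item For every representation $z=a\odot b$ there is an orthogonal projection $P$ such that $\gamma(aP)\le T\sqrt\delta$ and $\gamma((I-P)b)\le T\sqrt\delta$.
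\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $z=\sum a_i'\otimes b_i'$ with $\Vert a_i'\Vert=\Vert b_i'\Vert$ and $\sum\Vert a_i'\Vert^2<\delta$, and use type $2$.

For (2), regard $a$ as a map $\C^n\to X$ and $b$ as the map $Y^*\to\C^n$ given by $y^*\mapsto(y^*(b_i))_i$. The operator $Y^*\to X$ associated with $z$ is then $ab$. Let $H_0:=b(Y^*)\cap\ker a$ and $H:=b(Y^*)\ominus H_0$, with orthogonal projections $P_{H_0}$ and $P_H$. Then $ab=(a|_H)(P_Hb)$, where $a|_H$ is injective and $P_Hb$ maps onto $H$.

Define $H'$ in the same way from the representation in (1). We now have two factorisations of one operator as a surjection followed by an injection. Hence there is an isomorphism $G\colon H'\to H$ with
\[
a'|_{H'}=aG,\qquad P_Hb=GP_{H'}b'.
\]
Let $Q$ be the orthogonal projection of $\C^n$ onto the spectral subspace of $(GG^*)^{1/2}$ corresponding to $[1,\infty)$. By the polar decomposition, $G^{-1}Q$ and $(P_H-Q)G$ are contractions. Put $P:=Q+P_{H_0}$. Then
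\[
aP=a'G^{-1}Q,\qquad (I-P)b=(P_H-Q)GP_{H'}b',
\]
and \eqref{ideal} gives both estimates.
\end{proof}

\begin{lemma}\label{lemamulticut}
Given $k\in\mathbb N$ and $T,M,\eta>0$, there is $\delta>0$ with the following property. Let $X$ have type $2$ with constant $T$. Let $a^1,\dots,a^k$ be rows and $b^1,\dots,b^k$ be columns over $X$, all of the same length, such that
\[
\gamma(a^r),\gamma(b^r)\le M\quad\text{for all }r,\qquad \Vert a^r\odot b^s\Vert<\delta\quad\text{for }r<s.
\]
Then there are mutually orthogonal self-adjoint projections $E_1,\dots,E_k$ with sum $I$ such that $\Vert a^rE_s\odot b^r\Vert\le\eta$ whenever $r\ne s$.
\end{lemma}

\begin{proof}
We argue by induction on $k$, the case $k=1$ being trivial. Combine $b^2,\dots,b^k$ into one column with entries in $\ell_2^{k-1}(X)$. Its product with $a^1$ has norm less than $k\delta$. Put $\rho:=T\sqrt{k\delta}$. Lemma \ref{lemacut} gives an orthogonal projection $P$ with
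\[
\gamma(a^1P)\le\rho,\qquad \gamma((I-P)b^s)\le\rho\quad(s\ge2).
\]
For $2\le r<s$, the tensor
\[
a^rP\odot Pb^s=a^r\odot b^s-a^r\odot(I-P)b^s
\]
has norm less than $\delta+M\rho$. A unitary change of coordinates affects neither $\odot$ nor $\gamma$. So, for $\delta$ small, the induction hypothesis applies in the range of $P$. It gives $E_2,\dots,E_k$ with sum $P$ which satisfy the required estimates for $r,s\ge2$. Put $E_1:=I-P$. If exactly one of $r,s$ equals $1$, then $\Vert a^rE_s\odot b^r\Vert\le M\rho$ by \eqref{ideal} and \eqref{average}. This is at most $\eta$ for $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teotype}]
Let $A$ be amenable and of type $2$. Both properties pass to the unitisation, so we assume that $A$ is unital. Let $T$ be a type $2$ constant of $A$.

Approximate the terms of an approximate diagonal by finite tensors $m$, add $(1-\pi(m))\otimes1$ to each, and apply Lemma \ref{lemacut}(1). This gives $C\ge1$ such that, for every finite set $F\subseteq A$ and every $\delta>0$, there is $m=a\odot b$ with
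\begin{equation}\label{diag}
\gamma(a),\gamma(b)\le C,\qquad\pi(m)=1,\qquad\Vert y\cdot m-m\cdot y\Vert<\delta\quad(y\in F).
\end{equation}
For such $m$ write $\Psi(S):=\pi(aS\odot b)$. Then $\Psi(I)=1$ and $\Vert\Psi(S)\Vert\le C^2\Vert S\Vert$. Fix a closed left ideal $J$ of $A$.

\emph{Step 1: $J$ has a right approximate identity bounded by $C^2+1$.} Let $F=\{y_1,\dots,y_k\}\subseteq J$, take $m$ as in \eqref{diag}, and let $q\colon A\to A/J$ be the quotient map. Since $(\mathrm{id}\otimes q)(m\cdot y_r)=0$, we have $\Vert y_ra\odot q(b)\Vert<\delta$ for every $r$. Combine $y_1a,\dots,y_ka$ into one row with entries in $\ell_2^k(A)$, and put $\rho:=T\sqrt{k\delta}$. Lemma \ref{lemacut} gives $P$ with $\gamma(y_raP)\le\rho$ for all $r$ and $\gamma((I-P)q(b))\le\rho$.

Put $e:=\Psi(I-P)$, so that $\Vert e\Vert\le C^2$. The element $q(e)$ is the image of $a\odot(I-P)q(b)$ under the module action $A\pten(A/J)\to A/J$. Thus \eqref{average} yields
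\[
\Vert q(e)\Vert\le C\rho,\qquad \Vert y_r-y_re\Vert=\Vert\pi(y_raP\odot b)\Vert\le C\rho.
\]
Since $\rho$ is arbitrarily small, we may replace $e$ by a nearby element of $J$. This proves Step 1.

\emph{Step 2: $J$ has a right identity.} Suppose not. For $l\in J$, let $R_l\colon J\to J$ be right multiplication by $l$. If $R_l$ were invertible, there would be $e\in J$ with $el=l$. Then $(ye-y)l=0$, and so $ye=y$, for all $y\in J$. Hence $R_l$ is not invertible, and $\Vert\mathrm{id}_J-R_l\Vert\ge1$.

Put $K:=\Vert1\Vert+C^2+1$ and fix $k\in\mathbb N$. Let $\delta$ be given by Lemma \ref{lemamulticut} for $M=CK$ and $\eta=1/(8k)$, and put $\delta':=\delta/(K+C^2)$. Using Step 1 and the previous paragraph alternately, choose $l_1,y_1,\dots,l_k,y_k\in J$ such that the elements $w_s:=1-l_s$ satisfy
\[
\Vert w_s\Vert\le K,\qquad \Vert y_s\Vert=1,\qquad\Vert y_sw_s\Vert>\tfrac12,\qquad\Vert y_rw_s\Vert<\delta'\quad(r<s).
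\]
Take $m=a\odot b$ as in \eqref{diag} for $\{y_1,\dots,y_k\}$ and $\delta'$. For $r<s$, the tensor
\[
y_ra\odot bw_s=(y_r\cdot m-m\cdot y_r)\cdot w_s+m\cdot(y_rw_s)
\]
has norm less than $\delta$. Let $E_1,\dots,E_k$ be the projections that Lemma \ref{lemamulticut} gives for $a^r=y_ra$ and $b^r=bw_r$. The elements $d_s:=\Psi(E_s)$ satisfy $\sum_sd_s=1$ and $\Vert y_rd_sw_r\Vert\le\eta$ for $r\neq s$.

Let $d=\sum_sc_sd_s$, where $\max_s|c_s|=|c_r|=1$. Then $\Vert d\Vert\le C^2$, and
\[
K\Vert d\Vert\ge\Vert y_rdw_r\Vert=\Big\Vert c_ry_rw_r+\sum_{s\ne r}(c_s-c_r)y_rd_sw_r\Big\Vert\ge\tfrac12-2k\eta=\tfrac14 .
\]
So $A$ contains a $4KC^2$-isomorphic copy of $\ell_\infty^k$ for every $k$. This contradicts type $2$, because $\ell_\infty^{2^j}$ contains $j$ unit vectors all of whose signed sums have norm $j$.

\emph{Step 3: conclusion.} Every maximal left ideal $J$ is closed, so it has a right identity $e$. Then $A=J\oplus A(1-e)$, and $A(1-e)$ is a minimal left ideal not contained in $J$. Hence the sum of the minimal left ideals lies in no maximal left ideal, and so it equals $A$. By the Wedderburn--Artin theorem, $A$ is a finite product of matrix algebras over division algebras of the form $fAf$, with $f$ idempotent. These division algebras are Banach algebras, so they equal $\C$ by the Gelfand--Mazur theorem.
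\end{proof}

The next theorem shows that type $2$ cannot be replaced by any smaller type, even if we add uniform convexity and the MAP.

\begin{theorem}\label{teoexample}
Let $1<p<2$. There is an infinite-dimensional, separable, unital, amenable Banach algebra which is uniformly convex, has type $p$ and has the MAP.
\end{theorem}

The algebra will be an interpolation space between two completions of an algebra $L$, which we now describe.

Choose increasing primes $q_n$ and pairwise disjoint alphabets $W_n=\mathbb F_{q_n}^2\times\{0,1\}$ such that
\[
q_n\ge 2+4(|W_1|+\dots+|W_{n-1}|).
\]
The letters in $W_n$ are said to have \emph{level} $n$. Put $W:=\bigcup_nW_n$. Let $L$ be the unital algebra with generators $s_c,t_c$ $(c\in W)$ and relations
\[
t_cs_d=\delta_{cd}\,1\qquad(c,d\in W).
\]
The \emph{monomials} $w=s_{c_1}\cdots s_{c_k}t_{d_1}\cdots t_{d_l}$, with $k,l\ge0$, form a linear basis of $L$. We call $(k,l)$ the \emph{bidegree} of $w$ and put $|w|:=k+l$. The coefficient of $w$ in $f\in L$ is denoted by $\widehat f(w)$. The spaces $L_s:=\sum_cs_cL$ and $L_t:=\sum_cLt_c$ are spanned by the monomials with $k\ge1$ and with $l\ge1$, respectively.

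Put $D_n:=\{1\}\cup\{s_c,t_c:c\text{ has level less than }n\}$ and $D:=\bigcup_nD_n$. The plane $\mathbb F_{q_n}^2$ has $q_n+1\ge2|D_n|$ directions. So we may assign distinct directions to the pairs $(x,\sigma)\in D_n\times\{-1,1\}$. The $q_n$ lines in the direction assigned to $(x,\sigma)$ partition the plane, and we say that they have \emph{label} $(x,\sigma)$. For such a line $\ell$ and for $\varepsilon\in\{-1,1\}^\ell$, define
\[
u_{\ell,\varepsilon}:=\frac12\sum_{\xi\in\ell}\varepsilon_\xi\,(x\,t_{\xi,0}+\sigma t_{\xi,1}),\qquad
v_{\ell,\varepsilon}:=\sum_{\xi\in\ell}\varepsilon_\xi\,(s_{\xi,0}-\sigma s_{\xi,1}\,x).
\]
Let $\U$ consist of all $t_c$ and all $u_{\ell,\varepsilon}$. Let $\V$ consist of all $s_c$ and all $v_{\ell,\varepsilon}$. The level of such an element is the level of $c$, or that of the plane containing $\ell$.

These elements are tailored to the tensors
\[
z_n^i:=q_n^{-2}\sum_{\xi\in\mathbb F_{q_n}^2}t_{\xi,i}\otimes s_{\xi,i}\qquad(i=0,1),
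\]
which satisfy $\pi(z_n^i)=1$. Indeed, averaging over the signs gives
\[
\begin{split}
\E_\varepsilon\,u_{\ell,\varepsilon}\otimes v_{\ell,\varepsilon}
={}&\frac12\sum_{\xi\in\ell}(xt_{\xi,0}\otimes s_{\xi,0}-t_{\xi,1}\otimes s_{\xi,1}x)\\
&+\frac\sigma2\sum_{\xi\in\ell}(t_{\xi,1}\otimes s_{\xi,0}-xt_{\xi,0}\otimes s_{\xi,1}x).
\end{split}
\]
When we add over the $2q_n$ lines of level $n$ labelled $(x,1)$ or $(x,-1)$, the terms containing $\sigma$ cancel. Therefore
\begin{equation}\label{commutator}
x\cdot z_n^0-z_n^1\cdot x=q_n^{-2}\sum_{\ell\text{ labelled }(x,\pm1)}\E_\varepsilon\,u_{\ell,\varepsilon}\otimes v_{\ell,\varepsilon}\qquad(x\in D_n).
\end{equation}

Let $B$ be the absolutely convex hull of all finite products of elements of $\U\cup\V$, including the empty product $1$. Let $\Vert\cdot\Vert_0$ be its Minkowski functional, which is a submultiplicative seminorm on $L$. We call a product \emph{ordered} if it has the form $v_1\cdots v_ju_1\cdots u_k$ with $v_i\in\V$, $u_i\in\U$ and $j,k\ge0$.

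\begin{lemma}\label{lemanorm0}
The set $B$ is the absolutely convex hull of the ordered products. Moreover, $|\widehat f(1)|\le\Vert f\Vert_0$ and $|\widehat f(w)|\le2\Vert f\Vert_0$ for every $f\in L$ and every monomial $w$. In particular, $\Vert\cdot\Vert_0$ is a norm.
\end{lemma}

\begin{proof}
We claim that $uv$ lies in the absolutely convex hull of $D$ whenever $u\in\U$ and $v\in\V$. This is immediate if $u=t_c$ or $v=s_c$. It is also immediate if the levels differ, since then $uv=0$. If $\ell$ and $\ell'$ lie in the same plane and have labels $(x,\sigma)$ and $(x',\sigma')$, then
\[
u_{\ell,\varepsilon}\,v_{\ell',\varepsilon'}=\frac12\sum_{\xi\in\ell\cap\ell'}\varepsilon_\xi\varepsilon'_\xi\,(x-\sigma\sigma'x').
\]
If $\ell=\ell'$, every summand vanishes. If $\ell\neq\ell'$, there is at most one summand. This proves the claim.

Since $D\subseteq\{1\}\cup\U\cup\V$, a product which is not ordered is an absolutely convex combination of products with fewer factors. The first assertion follows by induction. A non-empty ordered product lies in $L_s$ or in $L_t$, so its coefficient at $1$ is zero. Hence $|\widehat f(1)|\le\Vert f\Vert_0$.

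Now let $w=s_{c_1}\cdots s_{c_k}t_{d_1}\cdots t_{d_l}$, and let $\psi_w(f)$ be the coefficient of $1$ in $t_{c_k}\cdots t_{c_1}\,f\,s_{d_l}\cdots s_{d_1}$. Then $|\psi_w(f)|\le\Vert f\Vert_0$. If $k,l\ge1$ and $c_k=d_1$, let $w'$ be obtained from $w$ by deleting $s_{c_k}t_{d_1}$. The relations give
\[
\psi_w(f)=\widehat f(w)+\widehat f(w')+\widehat f(w'')+\cdots,
\]
where the sum stops when no further deletion is possible. So $\widehat f(w)$ equals either $\psi_w(f)$ or $\psi_w(f)-\psi_{w'}(f)$.
\end{proof}

The second norm on $L$ comes from an inner product.

\begin{lemma}\label{lemanorm1}
There is $\kappa\ge1$ such that the norm
\[
\Vert f\Vert_1:=\kappa\Big(\sum_w(1+|w|)^4\,|\widehat f(w)|^2\Big)^{1/2}
\]
is submultiplicative on $L$.
\end{lemma}

\begin{proof}
Write $|f|$ for the unweighted $\ell_2$-norm of the coefficients of $f$, and $f_{kl}$ for the part of $f$ of bidegree $(k,l)$. Put $\omega(k,l):=(1+k+l)^2$, and let $\Vert f\Vert$ denote the norm in the statement with $\kappa=1$.

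For $f,h\in L$, the product $f_{kl}h_{k'l'}$ has bidegree
\[
(i,j)=(k+(k'-l)_+,\ l'+(l-k')_+).
\]
Its coefficients are the entries of a matrix product, in which one sums over the $\min(l,k')$ cancelled letters. So $|f_{kl}h_{k'l'}|\le|f_{kl}|\,|h_{k'l'}|$ by the Cauchy--Schwarz inequality. Since $\omega(i,j)\le2\omega(k,l)+2\omega(k',l')$, we get
\[
\omega(i,j)|(fh)_{ij}|\le2\sum\omega(k,l)|f_{kl}|\,|h_{k'l'}|+2\sum|f_{kl}|\,\omega(k',l')|h_{k'l'}|.
\]
Both sums run over the quadruples $(k,l,k',l')$ which produce $(i,j)$.

For fixed $(k',l')$, the map $(k,l)\mapsto(i,j)$ is at most $(k'+1)$-to-one. Hence the $\ell_2$-norm over $(i,j)$ of the first sum is at most
\[
\Vert f\Vert\sum_{k',l'}\sqrt{k'+1}\,|h_{k'l'}|\le\kappa_0\Vert f\Vert\,\Vert h\Vert,\qquad
\kappa_0^2:=\sum_{k',l'\ge0}\frac{k'+1}{(1+k'+l')^4}<\infty .
\]
The second sum is treated symmetrically. Thus $\kappa=4\kappa_0$ works.
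\end{proof}

Let $A_0$ and $A_1$ be the completions of $L$ under $\Vert\cdot\Vert_0$ and $\Vert\cdot\Vert_1$. A \emph{multiplier} is a linear map on $L$ which sends each monomial $w$ to a scalar multiple $\mu(w)w$. It is \emph{finitely supported} if $\mu$ is. The next lemma is the source of the MAP.

\begin{lemma}\label{lemamult}
There are finitely supported multipliers $F_j$ which are contractions on both $A_0$ and $A_1$ and which converge strongly to the identity on both spaces.
\end{lemma}

\begin{proof}
Put $\lambda_0:=1$ and $\lambda_n:=16q_n^2\lambda_{n-1}$. For a monomial $w$, let $N(w)$ be the sum of the numbers $\lambda_{\text{level of }c}$ over the letters $c$ of $w$, counted with multiplicity. For $\zeta$ in the sector $\Sigma:=\{\zeta\in\C:|\zeta|<2\operatorname{Re}\zeta\}$, define a multiplier by
\[
\Phi_\zeta w:=e^{-\zeta N(w)}w .
\]
We first show that $\Vert\Phi_\zeta f\Vert_0\le1$ for every ordered product $f$. By Lemma \ref{lemanorm0}, this means that $\Phi_\zeta$ is a contraction on $A_0$. We will use the estimate
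\begin{equation}\label{damping}
|e^{-\zeta\lambda_n}|\,\big(1+4q_n^2\,|e^{-\zeta\mu}-1|\big)\le1\qquad(\zeta\in\Sigma,\ |\mu|\le2\lambda_{n-1}).
\end{equation}
It holds because $1+R(e^y-1)\le e^{Ry}$ for $R\ge1$ and $y\ge0$, and because $8q_n^2\lambda_{n-1}|\zeta|\le\lambda_n\operatorname{Re}\zeta$.

Each $v\in\V$ of level $n$ splits as $v=v^0+v^1$ with $\Vert v^0\Vert_0,\Vert v^1\Vert_0\le q_n$. Here $v^0$ is a combination of the $s_c$ with $c\in W_n$, and $v^1$ is a combination of the $s_cx$ with $c\in W_n$, for a single $x\in D_n$. Each $u\in\U$ splits in the same way, with $t_c$ and $xt_c$ in place of $s_c$ and $s_cx$.

Let $h\in L_s$ and $x\in D_n$. Then $\Phi_\zeta(xh)=e^{-\zeta\mu}x\,\Phi_\zeta h$, where $\mu=0$ if $x=1$, $\mu=\lambda_r$ if $x=s_c$, and $\mu=-\lambda_r$ if $x=t_c$, with $r<n$ the level of $c$. In the last case we use that every monomial of $h$ starts with some $s_d$, which $t_c$ either cancels or annihilates. Consequently, for $v\in\V$ of level $n$,
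\[
\Phi_\zeta(vh)=e^{-\zeta\lambda_n}\big(v+(e^{-\zeta\mu}-1)v^1\big)\,\Phi_\zeta h .
\]
By \eqref{damping}, $\Vert\Phi_\zeta(vh)\Vert_0\le\Vert\Phi_\zeta h\Vert_0$. Symmetrically, $\Vert\Phi_\zeta(hu)\Vert_0\le\Vert\Phi_\zeta h\Vert_0$ for $h\in L_t$ and $u\in\U$.

These two inequalities let us remove factors from the ends of an ordered product until at most one factor from $\V$ and one from $\U$ remain. As $\Phi_\zeta1=1$, it remains to treat $f=v$, $f=u$ and $f=vu$. Let $n$ be the largest level of a factor of $f$, and let $\Lambda\ge\lambda_n$ be the sum of the $\lambda_r$ over the levels $r$ of the factors. Splitting the factors writes $f$ as a sum of at most four terms $f_i$ with $\Vert f_i\Vert_0\le q_n^2$. In each $f_i$, all monomials have the same value of $N$, namely $\Lambda+\mu_i$ with $0\le\mu_i\le2\lambda_{n-1}$. Indeed, the only possible cancellation is between the two elements of $D_n$ which meet in the middle of $v^1u^1$. Therefore
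\[
\Phi_\zeta f=e^{-\zeta\Lambda}\Big(f+\sum_i(e^{-\zeta\mu_i}-1)f_i\Big),
\]
and \eqref{damping} gives $\Vert\Phi_\zeta f\Vert_0\le1$.

The operator-valued map $\zeta\mapsto\Phi_\zeta$ is bounded on $\Sigma$, and $\zeta\mapsto\Phi_\zeta f$ is holomorphic for $f$ in the dense subspace $L$. So the map is holomorphic for the operator norm of $A_0$. Let $\mathcal M$ be the closure of the finitely supported multipliers in that norm. For real $\zeta\ge1$ we have $\sum_n|W_n|e^{-\zeta\lambda_n}<1$, and hence $\sum_we^{-\zeta N(w)}<\infty$. The operators $f\mapsto\widehat f(w)w$ have norm at most $2$ by Lemma \ref{lemanorm0}. Thus $\Phi_\zeta\in\mathcal M$ for real $\zeta\ge1$. The identity theorem, applied in the quotient by $\mathcal M$, shows that $\Phi_\zeta\in\mathcal M$ for all $\zeta\in\Sigma$.

Choose a finitely supported multiplier $G_j$ with $\Vert G_j-\Phi_{1/j}\Vert\le1/j$, and put $F_j:=(1+1/j)^{-1}G_j$. This is a contraction on $A_0$. Its eigenvalues therefore have modulus at most $1$, so it is also a contraction on $A_1$, where the monomials are orthogonal. Finally, $F_jw\to w$ for every monomial $w$, and strong convergence follows.
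\end{proof}

\begin{proof}[Proof of Theorem \ref{teoexample}]
The coefficient functionals extend continuously to $A_0$ and to $A_1$. They separate points in both spaces, because $F_jf$ depends only on the coefficients of $f$. So $(A_0,A_1)$ is a compatible couple inside the space of all families of coefficients. For $f\in A_0\cap A_1$ we have $F_jf\to f$ in both norms. Hence $L$ is dense in $A_0\cap A_1$, and the two products agree on this intersection.

Define $\theta\in(0,1)$ by $1/p=1-\theta/2$, and let $A:=[A_0,A_1]_\theta$ be the complex interpolation space. We use the following standard facts \cite[Theorems 4.1.2, 4.2.2, 4.4.1 and 5.1.2]{bl}.
\begin{itemize}
\item Linear and bilinear maps with endpoint norms $M_0$ and $M_1$ have interpolated norm at most $M_0^{1-\theta}M_1^\theta$.
\item The intersection $A_0\cap A_1$ is dense in $A$, and $\Vert f\Vert_A\le\Vert f\Vert_0^{1-\theta}\Vert f\Vert_1^\theta$ for $f$ in it.
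\item Vector-valued $L_r$-spaces over a finite measure space interpolate isometrically.
\end{itemize}
It follows that $A$ is a unital Banach algebra containing $L$ as a dense subalgebra. In particular it is separable and infinite-dimensional. The $F_j$ are finite-rank contractions on $A$ which converge strongly to the identity, so $A$ has the MAP.

The map $(f_i)_{i\le n}\mapsto\sum\varepsilon_if_i$ is a contraction from $\ell_1^n(A_0)$ to $L_1(A_0)$ and from $\ell_2^n(A_1)$ to $L_2(A_1)$. By interpolation, $A$ has type $p$. Similarly, $(f,h)\mapsto(f+h,f-h)$ has norm $1$ from $\ell_1^2(A_0)$ to $\ell_\infty^2(A_0)$, and norm $\sqrt2$ on $\ell_2^2(A_1)$. Let $p'=2/\theta$ be the conjugate exponent of $p$. Interpolation gives Clarkson's inequality
\[
\Vert f+h\Vert_A^{p'}+\Vert f-h\Vert_A^{p'}\le2\big(\Vert f\Vert_A^p+\Vert h\Vert_A^p\big)^{p'/p},
\]
so $A$ is uniformly convex.

It remains to prove amenability. We have $\Vert s_c\Vert_A,\Vert t_c\Vert_A\le(4\kappa)^\theta$, so $(z_n^0)$ is bounded in $A\pten A$. At level $n$, each $u_{\ell,\varepsilon}$ and each $v_{\ell,\varepsilon}$ belongs to $B$. Each is also a combination of $2q_n$ monomials of length at most $2$, with coefficients of modulus at most $1$. So their norms in $A$ are at most $(9\kappa\sqrt{2q_n})^\theta$. By \eqref{commutator},
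\[
\Vert x\cdot z_n^0-z_n^1\cdot x\Vert\le\frac2{q_n}(162\kappa^2q_n)^\theta\qquad(x\in D_n).
\]
The right-hand side tends to $0$ because $\theta<1$. Using this for $x$ and for $1$, we obtain
\[
x\cdot z_n^0-z_n^0\cdot x=(x\cdot z_n^0-z_n^1\cdot x)-(z_n^0-z_n^1)\cdot x\longrightarrow0\qquad(x\in D).
\]
Since $(z_n^0)$ is bounded, the elements $x\in A$ with $x\cdot z_n^0-z_n^0\cdot x\to0$ form a closed subalgebra. It contains $D$, so it is all of $A$. As $\pi(z_n^0)=1$, the sequence $(z_n^0)$ is a bounded approximate diagonal.
\end{proof}

\begin{remark}
The sequence $(z_n^0)$ has no norm-convergent subsequence. A limit would be an exact diagonal, and an algebra with the AP and an exact diagonal is finite-dimensional (see \cite{oza}). At $\theta=1$ the gain $q_n^{\theta-1}$ disappears, as Theorem \ref{teotype} predicts.
\end{remark}

\section{Applications of the main results}

Type $2$ passes to subspaces and quotients. So Theorem \ref{teotype} excludes a large class of spaces, whatever their approximation properties.

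\begin{corollary}
Let $2\le p<\infty$. Let $Z$ be a Banach algebra whose underlying space is isomorphic to a subspace of a quotient of an $\mathcal L_p$-space, or of the Schatten class $S_p$. Then every continuous homomorphism from an amenable Banach algebra into $Z$ has finite rank. In particular, there is no amenable Banach algebra isomorphic as a Banach space to $L_p[0,1]$.
\end{corollary}

\begin{proof}
These spaces have type $2$ (see \cite{tj}). The closure of the range of the homomorphism is amenable, so Theorem \ref{teotype} applies to it.
\end{proof}

We now answer question (c).

\begin{corollary}\label{cororunde}
There are a reflexive amenable Banach algebra $A$ with the MAP and a closed left ideal $J$ of $A$ such that $A/J$ fails the AP.
\end{corollary}

\begin{proof}
Let $A$ be the algebra constructed for Theorem \ref{teoexample}. Choose a letter $c_n\in W_n$ for each $n$, and define
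\[
Rf:=(\widehat f(t_{c_n}))_n,\qquad V\alpha:=\sum_n\alpha_nt_{c_n}.
\]
The maps $R\colon A_1\to\ell_2$, $V\colon\ell_2\to A_1$ and $V\colon\ell_1\to A_0$ are clearly bounded.

We check that $R\colon A_0\to\ell_1$ is a contraction. Let $f$ be an ordered product. If $f=1$ or $f\in L_s$, then $Rf=0$. Otherwise the last factor of $f$ belongs to $\U$ and has some level $n$. Then only the $n$-th coordinate of $Rf$ can be non-zero. That coordinate is the coefficient of $1$ in $fs_{c_n}$, so it has modulus at most $1$ by Lemma \ref{lemanorm0}.

By interpolation, $R\colon A\to\ell_p$ and $V\colon\ell_p\to A$ are bounded. Checking on monomials gives
\[
R(f\,V\alpha)=\widehat f(1)\,\alpha\qquad(f\in A,\ \alpha\in\ell_p).
\]

Since $p'>2$, Davie's theorem \cite{dav} gives a closed subspace of $\ell_{p'}$ failing the AP. Its dual is a quotient $\ell_p/F$, which also fails the AP. Let $J$ be the closed left ideal generated by $V(F)$. Then $V(F)\subseteq J$ and $R(J)\subseteq F$. So $V$ and $R$ induce operators $\ell_p/F\to A/J\to\ell_p/F$ whose composition is the identity. Thus $\ell_p/F$ is isomorphic to a complemented subspace of $A/J$, and $A/J$ fails the AP.
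\end{proof}

\begin{remark}
We do not know whether $\ell_p$ or $L_p[0,1]$ carries an amenable product when $1<p<2$. Theorem \ref{teoexample} shows that their type, uniform convexity and the MAP are not enough to rule this out.
\end{remark}

\end{document}
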